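\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{IntroDef}[IntroThm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{IntroEx}[IntroThm]{Example}
\newtheorem{IntroRemark}[IntroThm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sK}{{\mathcal K}}
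\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\un}{{\mathbf 1}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\CW}{\widetilde{\rm CH}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Mor}{{\rm Mor}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\del}{\partial}
\newcommand{\qf}[1]{\langle #1\rangle}

\begin{document}

\title{Quantum Chow-Witt rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We construct quantum cohomology with coefficients in Milnor-Witt $K$-theory, and in particular quantum Chow-Witt and Witt rings, over any field of characteristic zero. The construction applies to spin Fano varieties on which the rational curves through each point have the expected dimension. These include the spin homogeneous varieties, split or not, and general hypersurfaces of even index at least four. The Chow-Witt groups themselves need not carry a quantum product: rational curves deform the Rost-Schmid differential as well, by a multiple of $\eta$. Modulo $\eta$ we recover the small quantum Chow ring. Over $\R$, inverting $[-1]$ gives the complex of holomorphic discs with boundary on the real locus, with integer coefficients. We compute the quantum Witt rings of odd-dimensional projective spaces and of even Grassmannians.
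\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The counts of rational curves on a smooth projective variety fit together into an associative deformation of the intersection product, the quantum product; see \cite{RT}, \cite{KM}, \cite{FP}. For a real variety there is a companion theory, the Floer cohomology of the real locus, built from signed counts of holomorphic discs \cite{FOOO}, \cite{FOOO2}, \cite{BC}. Quadratic enumerative geometry looks for invariants over a general field $k$, with values in the Grothendieck-Witt ring $\GW(k)$, which have the complex count as rank and the real count as signature.

Since Kontsevich \cite{Kon}, torus localization has been a principal means of computing Gromov-Witten invariants. Levine \cite{Lev} found its counterpart for the cohomology of the Witt sheaf $\sW$, in which $\SL_2^n$ or the normalizer of its maximal torus takes the place of $\G_m^n$. Levine and Pauli \cite{LP} used this to count twisted cubics. Kass, Levine, Solomon and Wickelgren \cite{KLSW} constructed quadratic counts of rational curves through points on del Pezzo surfaces, studied further in \cite{BRW}. As far as I know, there has been no quadratic version of quantum cohomology itself, that is, no ring in which Chow-Witt classes are multiplied by counting curves. The purpose of this paper is to construct one.

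The obvious attempt fails. Let $h\in\CH^1(\P^3)$ be the hyperplane class. The classes $h^2$ and $h^3$ lift to the Chow-Witt ring $\CW^*(\P^3)$, while $h$ does not, because ${\rm Sq}^2h\neq0$. But in quantum cohomology
\[
h^2*h^3=qh,
\]
so no product on $\CW^*(\P^3)[q]$ lifts the quantum product.

The remedy is to deform the differential of the Rost-Schmid complex along with the product. We need two conditions on the variety.

\begin{IntroDef}\label{def:intro}
Let $X$ be a smooth, projective, geometrically connected Fano variety of dimension $n$ over a field $k$ of characteristic zero.\\[3pt]
1. $X$ is {\em spin} if $c_1(T_X)\in2\CH^1(X)$ and $c_2(T_X)\equiv b^2\bmod 2\CH^2(X)$ for some $b\in\CH^1(X)$.\\[2pt]
2. $X$ is {\em level} if, for each geometric point $x$ and each $c\ge0$, the maps $f\colon\P^1\to X$ with $f(\infty)=x$ and $\deg f^*T_X=c$ form a scheme of dimension at most $c$.
\end{IntroDef}

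The first condition is the algebraic form of the hypothesis ``oriented and relatively spin'' of Floer theory. The name for the second is taken from Riedl-Yang \cite{RY}.

\begin{IntroEx}
1. Every projective homogeneous variety is level, since $T_X$ is globally generated. Those that are spin include the projective spaces of odd dimension, all smooth quadrics of even dimension, the Grassmannians $\Gr(r,2s)$, and the split flag varieties $G/B$.\\[2pt]
2. A smooth Fano hypersurface of degree $e$ in $\P^{n+1}$ is spin if its index $n+2-e$ is even. By the main theorem of \cite{RY}, a general hypersurface of index at least three is level.
\end{IntroEx}

Let $X$ be spin and level, and choose a spin structure (Definition~\ref{def:spin}). Fix an even integer $N>0$ dividing the anticanonical degree of every rational curve on $X$, and say that a curve has degree $d$ if its anticanonical degree is $Nd$. Let $C(X)$ be the Rost-Schmid complex of $X$ with coefficients in Milnor-Witt $K$-theory, with differential $\del$.

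\begin{IntroThm}[The $A_\infty$-relations: Theorem~\ref{thm:Ainfty}]
The stable maps with $m+1$ marked points define operations
\[
\mu_m=\sum_d q^d\mu_{m,d}\colon C(X)[q]\to C(X^m)[q],\qquad m\ge1,
\]
which satisfy the relations of an $A_\infty$-coalgebra. The operation $\mu_{2,0}$ is the diagonal, and $\mu_1$ vanishes modulo $q$ and modulo $\eta$. In particular $\del_q:=\del-\mu_1$ has square zero.
\end{IntroThm}

We write $QH^i(X,\sK^{MW}_l)$ for the cohomology of $(C(X)[q],\del_q)$, where $q$ has bidegree $(i,l)=(N,N)$. The part with $i=l$ is the {\em quantum Chow-Witt ring} $Q\CW^*(X)$. Inverting $\eta$ gives the {\em quantum Witt ring} $QH^*(X,\sW)$. That these are rings is our main result.

\begin{IntroThm}[The quantum product: Theorem~\ref{thm:main}]
$QH^*(X,\sK^{MW}_*)$ is an associative, unital, bigraded algebra over $K^{MW}_*(k)[q]$. Setting $q=0$ and setting $\eta=0$ define ring homomorphisms
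\[
\CW^*(X)\longleftarrow Q\CW^*(X)\longrightarrow Q\CH^*(X)
\]
to the Chow-Witt ring and to the small quantum Chow ring. If $\mu_1=0$, then $Q\CW^*(X)=\CW^*(X)[q]$ as a group, and the product is defined by Chow-Witt lifts of the three-point Gromov-Witten classes.
\end{IntroThm}

The real specialization explains why the differential has to change.

\begin{IntroThm}[Real points: Theorem~\ref{thm:real}]
Let $k=\R$. After inverting $[-1]$, $C(X)$ becomes the complex of integral semialgebraic chains on $X(\R)$. At a general real point, $\mu_{m,d}$ becomes the oriented moduli space of holomorphic discs in $(X(\C),X(\R))$ through that point, of Maslov index $Nd$, with $m+1$ cyclically ordered boundary points.
\end{IntroThm}

Thus $\del_q$ is the Floer differential in its Morse-Bott form, written in a way that makes sense over any field of characteristic zero. For $\P^n$ with $n\ge3$ odd, it imposes the relation $\eta q=0$. Over $\R$ this reads $2q=0$, in line with the computation of the integral Floer cohomology of $\R\P^n$ in \cite{FOOO2}. For even Grassmannians $\mu_1$ vanishes, and the analogy between $\SL_2$ and $\G_m$ that underlies \cite{Lev} persists in the quantum theory.

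\begin{IntroThm}[Even Grassmannians: Theorem~\ref{thm:Gr}]
For $0<r<s$, the quantum Witt ring of $\Gr(2r,2s)$ is
\[
Q\CH^*(\Gr(r,s))\otimes_{\Z[q_0]}W(k)[q],
\]
where the quantum parameter $q_0$ of $\Gr(r,s)$ maps to $\qf{u}q^2$ for some $u\in k^\times$.
\end{IntroThm}

\begin{IntroRemark}
We treat only genus zero and untwisted coefficients. I do not know how to remove the hypothesis that $X$ is level; this would seem to require virtual classes at the level of chains. As in Floer theory, the ring may depend on the spin structure, and we do not assert that it is commutative. Theorem~\ref{thm:real} identifies our chains with moduli spaces of discs, but we make no comparison with the perturbation schemes or orientation conventions of \cite{FOOO}.
\end{IntroRemark}

The shape of the theory is modelled on that of Fukaya, Oh, Ohta and Ono \cite{FOOO}. A disc is half of a real curve, and its boundary points are ordered; neither notion exists over a general field. Our substitute is the Milnor-Witt chain
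\[
[z_1-z_2][z_2-z_3]\cdots[z_{m-1}-z_m]\otimes d(z_1-z_2)\wedge\cdots\wedge d(z_{m-1}-z_m)
\]
on the space of configurations in $\A^1$ modulo translation. Its signature is the chamber $z_1<\cdots<z_m$. Over any field, the Steinberg relation forces its boundary to be that of the chamber. The relative chains we use adapt the relative cycles of Suslin-Voevodsky \cite{SV} and the Milnor-Witt correspondences of Calm\`es-Fasel \cite{CF}.

The paper is arranged as follows. In \S\ref{sec:chains} we set up a dg category of relative chains, and in \S\ref{sec:duality} we prove a form of Poincar\'e duality that survives a deformation of the differential. Spaces of rational curves are oriented in \S\ref{sec:orient}. The operations $\mu_m$ are constructed in \S\ref{sec:ops}, and the product in \S\ref{sec:product}. The real specialization is the subject of \S\ref{sec:real}, and \S\ref{sec:ex} contains the computations.

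\section{Rost-Schmid complexes and relative chains}\label{sec:chains}

Throughout, $k$ has characteristic zero. Extension fields of $k$ are finitely generated, discrete valuation rings are essentially of finite type over $k$, and smooth schemes are separated, equidimensional and of finite type. We write $[u]$ and $\eta$ for the generators of Milnor-Witt $K$-theory, $\qf{u}=1+\eta[u]$ and $\epsilon=-\qf{-1}$.

For $Y$ of finite type over a field $F$, we use the Rost-Schmid complex in its homological form
\[
C_p(Y/F)_j=\bigoplus_{y\in Y_{(p)}}K^{MW}_{p+j}(F(y);\omega_{F(y)/F}).
\]
We call $p$ the {\em dimension} and $j$ the {\em weight}, and we drop $F$ if $F=k$. For a uniformizer $\pi$ and units $u_i$, the residue is normalized by
\[
\del([\pi][u_1]\cdots[u_s]\otimes d\pi\wedge\omega)=[\bar u_1]\cdots[\bar u_s]\otimes\bar\omega .
\]
We refer to \cite{Rost}, \cite{Morel}, \cite{Feld}, \cite{Fasel} and \cite{AF} for proper push-forward, smooth pull-back, the projection formula, homotopy invariance, and the following facts. If $Y$ is smooth of dimension $n$, then $H_p(C(Y))_j=H^{n-p}(Y,\sK^{MW}_{n+j}(\omega_Y))$, and likewise with supports. The pull-back to a smooth divisor $\pi=0$ is multiplication by $[\pi]$ followed by the residue. The pull-back along any closed immersion of smooth schemes is computed by deformation to the normal cone. The quotient $C(Y)/\eta$ is the Gersten complex for Milnor $K$-theory.

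An {\em orientation} of a line bundle will mean a global section of its sheaf of generators modulo squares of units. An orientation of $\omega_Y$ defines a fundamental cycle $[Y]$.

Let $F\subset F'\subset F''$ be fields. For $x=a\otimes\omega\in K^{MW}_*(F'';\omega_{F''/F'})$ of dimension $p$ and weight $j$, and $x'=a'\otimes\omega'\in K^{MW}_*(F';\omega_{F'/F})$ of dimension $p'$ and weight $j'$, set
\[
x\times x'=\epsilon^{jp'}aa'\otimes\omega\wedge\omega'.
\]
This product is associative. Combined with base change, it gives the external product of chains. Since $K^{MW}_*$ is $\epsilon$-graded commutative and $\epsilon\qf{-1}=-1$, we have
\begin{equation}\label{eqn:signs}
\del(x\times x')=\del x\times x'+(-1)^px\times\del x',\qquad
x\times x'=(-1)^{pp'}\epsilon^{jj'}x'\times x .
\end{equation}

\begin{definition}\label{def:rel}
Let $Y,Y'$ be smooth over $k$. A {\em relative chain} $c\colon Y\to Y'$ of dimension $r$ and weight $j$ is a family of chains $c_y\in C_r(Y'_F/F)_j$, indexed by the field-valued points $y\in Y(F)$, with the following properties.\\[3pt]
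a) The family is compatible with extensions of $F$.\\[2pt]
b) There are closed subsets $Z'\subset Z\subset Y\times Y'$, proper over $Y'$, whose fibers over $Y$ have dimensions at most $r-1$ and $r$ respectively, such that each $c_y$ is supported in $Z$ and each $\del c_y$ in $Z'$.\\[2pt]
c) Let $R$ be a discrete valuation ring with fraction field $F$, and let $\Spec R\to Y$ have generic point $y$ and closed point $y_0$. For $\xi\in K^{MW}_*(F;\omega_{F/k})$, the part of $\del(c_y\times\xi)$ on the closed fiber of $Y'_R$ is $(-1)^rc_{y_0}\times\del\xi$.
\end{definition}

The graph of a proper morphism is a relative chain. So is the pull-back along a smooth morphism with oriented relative canonical bundle, and so is multiplication by $[t]$ for a unit $t$. A relative chain $\Spec k\to Y'$ is just a chain on $Y'$.

If $c$ is a relative chain, so is $\del c:=(\del c_y)_y$; property (c) follows from $\del^2=0$ on $Y'_R$. For a $k$-scheme $S$, define
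\[
c_*\colon C(S\times Y)\to C(S\times Y')
\]
as follows. If $\xi$ is supported at a point $x$, with image $y\in Y(k(x))$, then $c_y\times\xi$ is a chain on $S\times Z$, and $c_*\xi$ is its push-forward to $S\times Y'$.

\begin{lemma}\label{lem:action}
We have $\del c_*-(-1)^rc_*\del=(\del c)_*$.
\end{lemma}

\begin{proof}
Let $\tilde x$ be the normalization of the closure of $x$, and compute $\del(c_y\times\xi)$ on $\tilde x\times_YZ$. By the dimension bound in (b), each point of its support lies over the generic point of $\tilde x$ or over a point $v$ of codimension one. The generic point contributes $\del c_y\times\xi$. By (c), $v$ contributes $(-1)^rc_v\times\del_v\xi$. By (a) and the projection formula, the sum of the latter terms pushes forward to $(-1)^rc_*\del\xi$.
\end{proof}

Define composition and tensor product of relative chains by
\[
(c'c)_y=c'_*(c_y),\qquad (c\otimes c')_{(y,y')}=c_y\times c'_{y'},
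\]
where $c'_*$ is formed over the field of definition of $y$. For $c'c$, property (b) holds with the composites of the supports, and (c) follows from Lemma~\ref{lem:action} with $S=\Spec R$. Composition is associative and satisfies the Leibniz rule. By \eqref{eqn:signs},
\[
c\otimes c'=(c\otimes1)(1\otimes c')=(-1)^{rr'}\epsilon^{jj'}(1\otimes c')(c\otimes1).
\]
We thus obtain a symmetric monoidal dg category $\sA$. Its objects are symbols $Y\{j\}$, with $Y$ smooth and $j\in\Z$ a formal shift of weight. Its morphisms are the relative chains of the corresponding weight, and the symmetry of $\{j\}\otimes\{j'\}$ is $\epsilon^{jj'}$. The same definitions with Milnor $K$-theory give a category $\sA^M$, and reduction modulo $\eta$ is a symmetric monoidal dg functor $\sA\to\sA^M$.

The next lemma lets us work at the generic point.

\begin{lemma}\label{lem:generic}
Let $Y$ be connected, with function field $K$.\\[3pt]
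1. A relative chain $c\colon Y\to Y'$ is determined by its generic member $c_K\in C(Y'_K/K)$.\\[2pt]
2. Let $Z'\subset Z$ be as in Definition~\ref{def:rel}(b), and let $c_K\in C_r(Y'_K/K)_j$ be supported in $Z$. Regard $c_K$ as a chain on $Y\times Y'$, twisted by $\omega_Y^{-1}$, and suppose that its boundary is supported in $Z'$. Then $c_K$ extends to a relative chain.
\end{lemma}

\begin{proof}
Taking $\xi=[\pi]\otimes d\pi\wedge\omega$ in (c) shows that $c_y$ determines $c_{y_0}$. A regular system of parameters joins any point of $Y$ to the generic point by a sequence of discrete valuation rings. This proves (1).

For (2), let $e=\dim Y'-r$. As $Z$ has codimension at least $e$, the group
\[
H^e_{Z\setminus Z'}\bigl((Y\times Y')\setminus Z',\ \sK^{MW}_{\dim Y'+j}(\omega_{Y'})\bigr)
\]
is the group of chains of codimension $e$ supported in $Z$ with boundary in $Z'$. It contains $c_K$. The same description holds after base change to any essentially smooth scheme $T\to Y$, since $Z_T$ and $Z'_T$ again have codimensions at least $e$ and $e+1$. Pull-back in cohomology with supports therefore defines chains $c_y$ satisfying (a) and (b).

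Now take $T=\Spec R$. Then $c_y$ has no residue at the $r$-dimensional points of the closed fiber, as these are not in $Z'_T$. Moreover $c_{y_0}$ is the pull-back to the divisor $\pi=0$. These two statements give (c) for $\xi=\xi_0$ and for $\xi=[\pi]\xi_1$, where the $\xi_i$ are unramified. Every $\xi$ is a sum of two such elements.
\end{proof}

\section{Duality}\label{sec:duality}

Rational curves will give us a coproduct on chains. To turn it into a product we need Poincar\'e duality for a deformed differential.

Let $q$ be a variable of dimension $-N$ and weight $N$, with $N>0$ even. Let $\sD$ be the derived $\infty$-category of dg modules over $\sA[q]$. With the Day convolution it is a stable, presentably symmetric monoidal $\infty$-category, with unit $\un=\Spec k$. We identify a smooth scheme with the module it represents, and write $\Hom^{**}$ for the sum of the groups of morphisms over all shifts of dimension and weight. We usually suppress such shifts.

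For $E\in\sD$, let $C[E]$ be the complex of $\Z[q]$-modules obtained by evaluating $E$ on the objects $\Spec k\{j\}$. The functor $C[-]$ preserves colimits, and $C[Y]=C(Y)[q]$. Define $\sD^M$ in the same way from $\sA^M$, and let $C^M[E]$ be the result of applying $C[-]$ to the image of $E$ in $\sD^M$.

Let $\sN\subset\sD$ consist of those $E$ for which $C[S\otimes E]/q$ and $C^M[S\otimes E]/q$ are acyclic for all smooth $S$; here $-/q$ denotes the cone. This is the common kernel of a set of colimit-preserving functors, and it is a tensor ideal. Hence
\[
\sT:=\sD/\sN
\]
is a symmetric monoidal Bousfield localization of $\sD$ \cite[Proposition 2.2.1.9]{Lurie}. By construction, $E\mapsto E/q$ is conservative on $\sT$. There is an analogous quotient $\sT^M$ of $\sD^M$, with a symmetric monoidal functor $\sT\to\sT^M$. The results of this section hold in $\sT^M$ with the same proofs.

Let $\nu\colon Y\to Y$ be a morphism of $\sA[q]$ of dimension $-1$ and weight $0$, divisible by $q$, with $\del\nu=\nu\nu$. Let $(Y,\nu)$ be the module represented by $Y$, with its differential changed to $\del-\nu$. Its reduction modulo $q$ is the $\sA$-module represented by $Y$. Since reduction modulo $q$ is symmetric monoidal, the natural map
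\[
(Y,\nu)\otimes(Y',\nu')\to(Y\times Y',\ \nu\otimes1+1\otimes\nu')
\]
is invertible in $\sT$. For the same reason, the image of $(Y,\nu)$ in $\sT^M$ is $(Y,\nu\bmod\eta)$.

\begin{lemma}\label{lem:hom}
$\Hom^{**}_\sT(\un,(Y,\nu))$ is the homology of $(C(Y)[q],\del-\nu)$.
\end{lemma}

\begin{proof}
Let $E=(Y,\nu)$, and let $E\to LE$ be its localization. The map $C[E]\to C[LE]$ is a quasi-isomorphism modulo $q$, so it suffices to see that both complexes are derived $q$-complete. This holds for $C[LE]$ because $\un[q^{-1}]$ is in $\sN$. It holds for $C[E]$ because this complex vanishes in dimensions above $\dim Y$, and $q$ lowers dimension.
\end{proof}

\begin{proposition}\label{prop:duality}
Let $X$ be smooth and projective, with $\omega_X$ oriented, and let $\bX=(X,\nu)$. Let $\delta\in C(X\times X)$ be the image of $[X]$ under the diagonal, and suppose that $(\nu\otimes1+1\otimes\nu)\delta=0$. Then
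\[
\Hom^{**}_\sT(\bX,\un)\to\Hom^{**}_\sT(\un,\bX),\qquad\phi\mapsto(\phi\otimes1)\delta,
\]
is an isomorphism. If $\nu=0$, the morphism $\phi_a$ corresponding to a class $a$ acts on the homology of $C(X\times S)[q]$ by the slant product $\xi\mapsto p_{S*}(p_X^*a\cdot\xi)$.
\end{proposition}

\begin{proof}
Suppose first that $\nu=0$. Let $B\to\A^1$ be the deformation to the normal cone of the diagonal. The push-forward $T_X\to B$ and the restriction $B\to X\times X\times\G_m$ have composite zero in $\sA$. They give short exact sequences on $C(S\times-)$ and on $C(S\times-)/\eta$, so they form a cofiber sequence in $\sT$. By homotopy invariance, the pull-back $X\to T_X$ is invertible in $\sT$. Thus the composite
\[
e\colon X\times X\xrightarrow{\ [t]\otimes dt\ }X\times X\times\G_m\xrightarrow{\ \del\ }T_X\xleftarrow{\ \sim\ }X\to\Spec k
\]
is a morphism of $\sT$. On homology, after product with any $S$, it induces the pull-back along the diagonal followed by push-forward.

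Pulling back $a\times\delta$ along the diagonal of the first two factors and pushing forward gives $a$, up to a unit depending only on sign conventions. Hence $(e\otimes1)(1\otimes\delta)$ and $(1\otimes e)(\delta\otimes1)$ induce automorphisms of the homology of $C(S\times X)$ and of $C(S\times X)/\eta$, for all $S$. By the definition of $\sN$, both are invertible in $\sT$. Modify $e$ by an automorphism of one factor so that the first is the identity. The second is then an invertible idempotent, so it is the identity too. Thus $\delta$ is the coevaluation of a self-duality of $X$, and $\phi_a$ is $e(a\otimes-)$, normalized by $(\phi_a\otimes1)\delta=a$. This proves both statements for $\nu=0$.

In general, $\delta$ defines a morphism $\underline{\Hom}(\bX,\un)\to\bX$ in $\sT$, and we must show that it is invertible. The commutative algebra $\un/q$ is dualizable as an object of $\sT$, so extension of scalars to $\un/q$ commutes with internal Hom. It is also conservative. It takes $(\bX,\delta)$ and $(X,\delta)$ to the same pair, which reduces us to the case $\nu=0$.
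\end{proof}

\section{Orienting spaces of rational curves}\label{sec:orient}

From now on $X$ is spin and level, of dimension $n$, and $K=k(X)$. Let $\sK(X)$ be the fundamental groupoid of the $K$-theory space of $X$; this is Deligne's Picard groupoid of virtual bundles \cite{Deligne}.

\begin{lemma}
There exist $v\in\sK(X)$, a very ample invertible sheaf $\sL$, and a perfect complex $P$ with support of codimension at least three, together with an isomorphism in $\sK(X)$
\begin{equation}\label{eqn:spin}
T_X\cong v+v+\sL+\sL^{-1}+P+(n-4)\sO_X .
\end{equation}
\end{lemma}

\begin{proof}
Write $c_1(T_X)=2c_1(A)$ for a line bundle $A$, and choose $\sL$ with $c_1(\sL)\equiv b+c_1(A)\bmod2$. The class
\[
x=[T_X]-2[A]-[\sL]-[\sL^{-1}]-(n-4)\in K_0(X)
\]
has rank zero and trivial determinant, so it lies in the step $F^2$ of the filtration by codimension of support. Its second Chern class $c_2(T_X)-c_1(A)^2+c_1(\sL)^2$ is divisible by two. Since $c_2\colon F^2/F^3\to\CH^2(X)$ is an isomorphism \cite[Example 15.3.6]{Fulton}, we have $x\in2F^2+F^3$.
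\end{proof}

\begin{definition}\label{def:spin}
A {\em spin structure} on $X$ consists of an orientation of $\omega_X$, together with $v$, $\sL$, $P$ and an isomorphism \eqref{eqn:spin}. For a map $f$ from a curve to $X$, we put $\ell(f)=\deg f^*\sL$.
\end{definition}

Conversely, \eqref{eqn:spin} implies
\begin{equation}\label{eqn:L}
c_1(T_X)=2c_1(v),\qquad c_1(\sL)^2\equiv c_2(T_X)+c_1(v)^2\bmod2 .
\end{equation}

Fix a spin structure. Let $z$ be the coordinate on $\P^1$, and let $\Mor_d$ be the scheme of maps $\P^1\to X$ of degree $d$, viewed over $X$ by evaluation at $\infty$. For $E\in\sK(X)$, let
\[
\lambda(E)=\det R\pi_*(f^*E(-\infty)),
\]
where $\pi$ is the projection from the universal curve. We regard $\lambda(E)$ as a graded line bundle, of degree $\deg f^*E$, with the Koszul sign rule. Then $\lambda$ is a symmetric monoidal functor on $\sK(X)$ \cite{Deligne}, and $\lambda(\sO_X)$ is trivial. We pair $\det V^\vee$ with $\det V$ by letting $e_r^\vee\wedge\cdots\wedge e_1^\vee$ be dual to $e_1\wedge\cdots\wedge e_r$; this is the convention compatible with exact sequences.

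Locally at $f$, $\Mor_d$ is cut out by $h^1(f^*T_X(-\infty))$ equations in a scheme smooth over $X$ of relative dimension $h^0(f^*T_X(-\infty))$ \cite[II.1.7]{Kollar}. As $X$ is level, $\Mor_d\to X$ is therefore a flat local complete intersection morphism of relative dimension $Nd$, with dualizing sheaf $\lambda(T_X)^{-1}$. A map through the generic point of $X$ is {\em free}, that is, $f^*T_X$ is globally generated \cite[II.3.11]{Kollar}. So the generic fiber of $\Mor_d\to X$ is smooth.

\begin{construction}
If $\Lambda$ is a graded line bundle of degree $r$, orient $\Lambda\otimes\Lambda$ by $(-1)^{r(r-1)/2}e\otimes e$, for any local generator $e$. The sign makes this rule compatible with the isomorphism $(\Lambda_1\otimes\Lambda_2)^{\otimes2}\cong\Lambda_1^{\otimes2}\otimes\Lambda_2^{\otimes2}$. We now orient the terms of \eqref{eqn:spin}.\\[3pt]
i) The rule applies directly to $\lambda(v)\otimes\lambda(v)$.\\[2pt]
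ii) Let $V=\pi_*(f^*\sL(-\infty))$ and $V'=\pi_*(f^*\sL\otimes\omega_\pi(\infty))$, vector bundles of rank $\ell(f)$. Then $\lambda(\sL)=\det V$, and Serre duality identifies $\lambda(\sL^{-1})$ with $\det V'$. Multiplication by $dz$ is an isomorphism $\theta\colon V\to V'$. It identifies $\lambda(\sL)\otimes\lambda(\sL^{-1})$ with $\det V\otimes\det V$, to which we apply the rule.\\[2pt]
iii) The line bundle $\lambda(P)$ is canonically trivial where $f$ misses the support of $P$. Evaluation $\Mor_d\times\P^1\to X$ is flat, so the complement of this locus has codimension at least two. Since $\Mor_d$ is Cohen-Macaulay, the trivialization extends.\\[3pt]
Through \eqref{eqn:spin}, these define an orientation $o$ of $\omega_{\Mor_d/X}$.
\end{construction}

The coordinate enters only in (ii), and only through $dz$. Hence $o$ is invariant under translation, and replacing $z$ by $tz$ multiplies $o$ by $t^{\ell(f)}$ modulo squares.

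We need the behavior of $o$ when a curve breaks. Let $\sC\to\A^1=\Spec k[s]$ be the blow-up of $\P^1\times\A^1$ at $z=s=0$. Its special fiber is $C_1\cup C_2$, with coordinates $z$ on $C_1$ and $z'=z/s$ on $C_2$. The node is the point $z=0$, $z'=\infty$. Let $\sM\to\A^1$ be the scheme of maps from the fibers of $\sC$ to $X$.

\begin{proposition}[Gluing]\label{prop:glue}
Let $(f_1,f_2)$ be a generic point of the special fiber of $\sM$, with $f_1$ and $f_2$ free. Near this point $\sM$ is smooth over $\A^1\times X$, and $s^{\ell(f_2)}o$ extends from $s\ne0$ to an orientation of $\omega_{\sM/\A^1\times X}$. Its restriction to $s=0$ is $o(f_2)\wedge o(f_1)$.
\end{proposition}

\begin{proof}
For a vector bundle $E$ on $X$ there is a natural exact sequence on $C_1\cup C_2$
\[
0\to f_2^*E(-\infty)\to f^*E(-\infty)\to f_1^*E(-\infty)\to0 .
\]
For $E=T_X$ it gives $H^1(f^*T_X(-\infty))=0$, hence smoothness, and its global sections are the tangent sequence of the fiber product of the two spaces of maps. In general it gives an isomorphism of symmetric monoidal functors $\lambda\cong\lambda_2\otimes\lambda_1$ on $\sK(X)$. So we may treat the terms of \eqref{eqn:spin} separately.

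The orientations (i) and (iii) are defined near $(f_1,f_2)$ on all of $\sM$ and are multiplicative. For (iii) we use that a general pair of free maps misses the support of $P$.

For (ii), the formulas for $V$ and $V'$ define vector bundles on $\sM$. On the special fiber we have exact sequences
\[
0\to V_2\to V\to V_1\to0,\qquad 0\to V_1'\to V'\to V_2'\to0,
\]
the second being Serre dual to the sequence for $E=\sL^{-1}$. As a section of $\omega_\pi(2\infty)$, the form $dz=s\,dz'$ vanishes to order one along $C_2$. In adapted bases, $\theta$ therefore has the matrix
\[
\begin{pmatrix}\theta_1+O(s)&O(s)\\ O(s)&s\theta_2+O(s^2)\end{pmatrix}.
\]
So $s^{-\ell(f_2)}\det\theta$ is an isomorphism, and it restricts to the map of graded lines $\det\theta_2\otimes\det\theta_1$ at $s=0$.
\end{proof}

\section{The operations and their relations}\label{sec:ops}

For $m\ge1$ and $(m,d)\neq(1,0)$, let $\bar M_{m,d}$ be the stack of genus zero stable maps to $X$ of degree $d$, with marked points $p_0,\ldots,p_m$ \cite{FP}. We view it over $X$ through $\ev_0$. Let $M_{m,d}$ be the open subscheme of maps with smooth domain and no automorphisms. Chains on $\bar M_{m,d}$ are understood to lie on its projective coarse moduli space. Put $r=Nd+m-2$.

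\begin{lemma}\label{lem:dim}
In each fiber of $\bar M_{m,d}\to X$, the maps with $e$ nodes form a set of dimension at most $r-e$. The maps with smooth domain and non-trivial automorphisms form a set of dimension at most $r-2$.
\end{lemma}

\begin{proof}
Consider a component of anticanonical degree $c$, with $a$ special points besides the one nearest to $p_0$. Once the image of the latter point is fixed, the component moves in a family of dimension at most $c+a-2$, since $X$ is level. Summing over the $e+1$ components gives $Nd+(m+e)-2(e+1)=r-e$.

A map with smooth domain and a non-trivial automorphism has $m=1$ and is of the form $g(z^l)$ with $l\ge2$. These maps form a family of dimension at most $Nd/l-1$. As $g$ is not constant, $Nd/l\ge2$, so this is at most $r-2$.
\end{proof}

\begin{construction}\label{con:mu}
Let $\T\to\bar M_{m,d}$ be the line bundle of tangent vectors at $p_0$, and let $\tilde M_{m,d}$ be the complement of the zero section over $M_{m,d}$. On a smooth curve, a non-zero tangent vector at $p_0$ amounts to a coordinate $z$ with pole at $p_0$, up to translation. So the functions
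\[
u_j=z(p_j)-z(p_{j+1}),\qquad 1\le j<m,
\]
are units on $\tilde M_{m,d}$. Requiring $z(p_i)=0$, for one chosen $i\ge1$, identifies $\tilde M_{m,d}$ with an open subscheme of $\Mor_d\times\A^{m-1}$. On the generic fiber of $\tilde M_{m,d}\to X$, define
\[
\tilde\alpha_{m,d}=[u_1]\cdots[u_{m-1}]\otimes o\wedge du_1\wedge\cdots\wedge du_{m-1}.
\]
This is independent of $i$, because $o$ is translation invariant. It is the product of the chain $1\otimes o$, of even dimension and weight, with the chains $\gamma_j=[u_j]\otimes du_j$, of dimension one and weight zero. By \eqref{eqn:signs}, the first factor is central and the $\gamma_j$ anticommute.

Let $\del_0$ denote the residue along the zero section of $\T$, and set
\[
\alpha_{m,d}=\del_0\tilde\alpha_{m,d},\qquad
\mu_{m,d}=(\ev_1,\ldots,\ev_m)_*\alpha_{m,d}\in C_r(X^m_K/K)_{-Nd}.
\]
We put $\mu_{1,0}=0$ and $\mu_m=\sum_dq^d\mu_{m,d}$. The sum is finite for reasons of dimension, and $\mu_m$ has dimension $m-2$ and weight zero.
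\end{construction}

\begin{ex}\label{ex:low}
Let $t$ be a local linear coordinate on the fibers of $\T$. For $m=1$ we have $o=t^{\ell(f)}(dt/t)\wedge\Omega$, with $\Omega$ a local generator of $\omega_{M_{1,d}/X}$. Since $\qf{t}=1+\eta[t]$,
\[
\alpha_{1,d}=\begin{cases}\eta\otimes\Omega&\text{on the components with $\ell(f)$ even,}\\0&\text{on the components with $\ell(f)$ odd.}\end{cases}
\]
For $m=2$ we may take $t=u_1$. Since $[t]\qf{t}=[t]\qf{-1}$, the chain $\alpha_{2,d}$ is given by an orientation of $\omega_{M_{2,d}/X}$. In particular, $\mu_{2,0}$ is the diagonal.
\end{ex}

\begin{lemma}
Each $\mu_{m,d}$ extends uniquely to a relative chain $X\to X^m$.
\end{lemma}

\begin{proof}
Locally on $M_{m,d}$, write $u_j=tv_j$ with $v_j$ a unit. Modulo squares, the differential form in $\tilde\alpha_{m,d}$ is $t^e\,dt\wedge\Omega$, for an integer $e$ and a generator $\Omega$ of $\omega_{M_{m,d}/X}$. Hence $\alpha_{m,d}=\beta\otimes\Omega$, where $\beta$ is a polynomial in $\eta$ and symbols of units.

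The scheme $M_{m,d}$ is a generically smooth local complete intersection, flat over $X$. Its fundamental class in Borel-Moore homology \cite{DJK} is a cycle of top dimension, and it equals $1\otimes\Omega$ at the generic points. So $1\otimes\Omega$ has no residues on $M_{m,d}$, and neither does $\beta\otimes\Omega$.

Now let $Z$ and $Z'$ be the images of $\bar M_{m,d}$ and $\bar M_{m,d}\setminus M_{m,d}$ in $X\times X^m$. By Lemma~\ref{lem:dim}, we may apply Lemma~\ref{lem:generic}.
\end{proof}

\begin{lemma}\label{lem:Steinberg}
If $x_1,\ldots,x_e\in F^\times$ have sum zero, then $[x_1]\cdots[x_e]=0$ in $K^{MW}_e(F)$.
\end{lemma}

\begin{proof}
We have $[x][-x]=0$, and $[x][y]=[x+y][-y/x]$ if $x+y\ne0$. The second identity is standard both in $K_2^M(F)$ and for Pfister forms, and $K_2^{MW}(F)$ injects into $K_2^M(F)\times I^2(F)$ \cite{Morel2}. Now use induction on $e$.
\end{proof}

\begin{theorem}[The $A_\infty$-relations]\label{thm:Ainfty}
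For each $m\ge1$ we have, in $\sA[q]$,
\[
\del\mu_m+\sum_{a+b=m+1}\ \sum_{i=1}^a(-1)^{(i-1)(b-1)+b}\,
(1^{\otimes i-1}\otimes\mu_b\otimes1^{\otimes a-i})\,\mu_a=0 .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:generic} we may work over $K$. The chain $\del\mu_{m,d}$ is the push-forward of $\del\alpha_{m,d}$. By Lemma~\ref{lem:dim}, the latter is a sum of residues $\del_E\alpha_{m,d}$ along irreducible divisors $E$ whose generic curve has two components $C_1\ni p_0$ and $C_2$. Let $d_1,d_2$ be their degrees, and let $I=\{j\mid p_j\in C_2\}$.\\[5pt]
{\em Case 1: $I$ is empty.} Then $d_2>0$. If $(m,d_1)\ne(1,0)$, the map $E\to X^m_K$ factors through the generic fiber of $\bar M_{m,d_1}$, which has dimension at most $r-2$. So the residue pushes forward to zero.

If $(m,d_1)=(1,0)$, then $E$ maps to the tautological $K$-point of $X_K$. Its contribution vanishes unless $\dim E=0$, that is, $Nd=2$. In that case there are no other kinds of divisors, so $\del\mu_{1,d}$ is supported at one $K$-rational point. Its push-forward to $\Spec K$ is zero, because it is a boundary and $X$ is proper. Hence $\del\mu_{1,d}=0$.

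\medskip
Suppose from now on that $b=|I|>0$, and put $a=m+1-b$. By Lemma~\ref{lem:dim}, the generic point $(f_1,f_2)$ of $E$ lies in $M_{b,d_2}\times_XM_{a,d_1}$, over a generic point of $M_{a,d_1}$. The map $f_1$ is free, so evaluation at the node is dominant, and therefore $f_2$ is free. Thus $\bar M_{m,d}$ is a smooth scheme at this point, and the smoothing parameter $t$ of the node is a local equation for $E$.

Let $\tilde E$ be the inverse image of $E$ in $\T$. Near the generic point of $E$, placed in the zero section of $\T$, the chain $\tilde\alpha_{m,d}$ has residues only along $\tilde E$ and the zero section. So $\del^2=0$ gives
\begin{equation}\label{eqn:corner}
\del_E\alpha_{m,d}+\del_0\del_{\tilde E}\tilde\alpha_{m,d}=0 .
\end{equation}
{\em Case 2: $I$ is not an interval.} Choose $i<j$ in $I$ with $j\ge i+2$ and no element of $I$ between them. Then $u_i,\ldots,u_{j-1}$ are units along $\tilde E$, and their sum $z(p_i)-z(p_j)$ vanishes on $\tilde E$. The residue $\del_{\tilde E}\tilde\alpha_{m,d}$ is a multiple of $[\bar u_i]\cdots[\bar u_{j-1}]$, which is zero by Lemma~\ref{lem:Steinberg}. By \eqref{eqn:corner}, $E$ does not contribute.\\[5pt]
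{\em Case 3: $I=\{i,\ldots,i+b-1\}$.} We claim that
\begin{equation}\label{eqn:residue}
\del_{\tilde E}\tilde\alpha_{m,d}=(-1)^{(i-1)(b-1)}\alpha_{b,d_2}\times\tilde\alpha_{a,d_1}.
\end{equation}

Let $U$ be a small neighborhood of the generic point of $\tilde E$ in $\T$, and normalize $z$ by $z(p_i)=0$. The universal curve over $U$ is the blow-up of $\P^1\times U$ along $z=t=0$. Let $\tau$ be the coordinate on $\G_m$, and put $s=t/\tau$ on $U\times\G_m$. The universal curve over $U\times\G_m$ is then the pull-back of $\sC$. This identifies $U\times\G_m$ with an open subscheme of $\sM_K\times\A^{m-1}$, the coordinates on the second factor being $u_j/s$ for $i\le j\le i+b-2$, and $u_j$ for the other $j$. The inverse map takes the stable map with its tangent vector, and sets $\tau=t/s$.

The fiber $s=0$ is open in $\tilde M_{b,d_2}\times_X\tilde M_{a,d_1}$. Since $z'=\tau z/t$, the function $\tau$ is a linear coordinate on the tangent line to $C_2$ at the node.

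Pull $\tilde\alpha_{m,d}$ back to $U\times\G_m$, viewing its differential form as a form relative to the $s$-line. Specialize it to $s=0$, using the ring homomorphism on Milnor-Witt $K$-theory that reduces units and sends $[s]$ to zero. We compute the result in two ways.

First, write $\tilde\alpha_{m,d}=(\beta_0+[t]\beta_1)\otimes dt\wedge\Omega$, with $\beta_0,\beta_1$ unramified and $dt\wedge\Omega$ a generator along $\tilde E$. As $t=s\tau$, the specialization is $(\bar\beta_0+[\tau]\bar\beta_1)\otimes d\tau\wedge\bar\Omega$. Its residue at $\tau=0$ is $\bar\beta_1\otimes\bar\Omega=\del_{\tilde E}\tilde\alpha_{m,d}$.

Second, use the definition of $\tilde\alpha_{m,d}$. By Proposition~\ref{prop:glue}, $o$ specializes to $o(f_2)\wedge o(f_1)$. The chains $\gamma_i,\ldots,\gamma_{i+b-2}$ specialize to the factors $\gamma$ of $\tilde\alpha_{b,d_2}$, and the remaining $\gamma_j$ to those of $\tilde\alpha_{a,d_1}$, in order. Moving the first group past $\gamma_1,\ldots,\gamma_{i-1}$, we find that the specialization is $(-1)^{(i-1)(b-1)}\tilde\alpha_{b,d_2}\times\tilde\alpha_{a,d_1}$. Taking the residue at $\tau=0$ proves \eqref{eqn:residue}.

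The dimension of $\alpha_{b,d_2}$ has the parity of $b$. So \eqref{eqn:corner} and \eqref{eqn:residue} give
\[
\del_E\alpha_{m,d}+(-1)^{(i-1)(b-1)+b}\alpha_{b,d_2}\times\alpha_{a,d_1}=0 .
\]
Summed over all $E$ with the given $I,d_1,d_2$, the product $\alpha_{b,d_2}\times\alpha_{a,d_1}$ pushes forward to $(1^{\otimes i-1}\otimes\mu_{b,d_2}\otimes1^{\otimes a-i})\mu_{a,d_1}$, by the projection formula. Summing over $I$, $d_1$ and $d_2$ completes the proof.
\end{proof}

\section{The quantum product}\label{sec:product}

For $m=1$, Theorem~\ref{thm:Ainfty} says that $\del\mu_1=\mu_1\mu_1$. So we have the object $\bX=(X,\mu_1)$ of $\sT$ and the differential $\del_q=\del-\mu_1$.

\begin{definition}
$QH^i(X,\sK_l^{MW})$ is the homology of $(C(X)[q],\del_q)$ in dimension $n-i$ and weight $l-n$. We set $Q\CW^i(X)=QH^i(X,\sK_i^{MW})$, and we let $QH^i(X,\sW)$ be the colimit of the groups $QH^i(X,\sK_l^{MW})$ under multiplication by $\eta$.
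\end{definition}

Using the orientation of $\omega_X$, reduction modulo $q$ gives a long exact sequence
\[
\cdots\to QH^{i-N}(X,\sK^{MW}_{l-N})\xrightarrow{\ q\ }QH^i(X,\sK^{MW}_l)\to H^i(X,\sK^{MW}_l)\to\cdots .
\]
Let $\Gamma_d=(\mu_{2,d}\otimes1)\delta\in C(X^3)$, and number the factors of $X^3$ by $1,2,0$. By Example~\ref{ex:low}, $\Gamma_d$ is the push-forward of $M_{2,d}$, equipped with an orientation, under $(\ev_1,\ev_2,\ev_0)$.

\begin{theorem}[The quantum product]\label{thm:main}
Let $X$ be spin and level, with a chosen spin structure. Then $QH^*(X,\sK^{MW}_*)$ is an associative bigraded $K^{MW}_*(k)[q]$-algebra with unit $[X]$. Its product $*$ has the following properties.\\[3pt]
1. Reduction modulo $q$ is a ring homomorphism to $H^*(X,\sK^{MW}_*)$.\\[2pt]
2. Reduction modulo $\eta$ is a ring homomorphism from $Q\CW^*(X)$ to $\CH^*(X)[q]$ with its small quantum product.\\[2pt]
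3. Suppose that $\mu_1=0$. Then $QH^*(X,\sK^{MW}_*)=H^*(X,\sK^{MW}_*)[q]$ as a group, each $\Gamma_d$ defines a class in $\CW^{2n-Nd}(X^3)$, and
\begin{equation}\label{eqn:product}
a*b=\sum_dq^d\,{\rm pr}_{0*}({\rm pr}_1^*a\cdot{\rm pr}_2^*b\cdot\Gamma_d).
\end{equation}
\end{theorem}

\begin{proof}
Write $\del_q$ also for the differentials of the tensor powers of $\bX$. The cases $m=2$ and $m=3$ of Theorem~\ref{thm:Ainfty} read
\[
\del_q\mu_2=\mu_2\del_q,\qquad
\del_q\mu_3+\mu_3\del_q=(1\otimes\mu_2)\mu_2-(\mu_2\otimes1)\mu_2 .
\]
So $\mu_2\colon\bX\to\bX\otimes\bX$ is a coassociative coproduct in the homotopy category of $\sT$.

Let $p\colon X\to\Spec k$ be the structure map, and let $d>0$. The chain $p\mu_{1,d}$ has positive dimension on a point, and $\mu_{1,d}[X]$ has dimension greater than $n$ on $X$. Both therefore vanish, so $p\colon\bX\to\un$ and $[X]\colon\un\to\bX$ are closed morphisms. Next,
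\[
(p\otimes1)\mu_{2,d}=0,\qquad(1\otimes p)\mu_{2,d}=0,\qquad\mu_{2,d}[X]=0 .
\]
Indeed, each of these is a push-forward from $\bar M_{2,d}$ along a map that forgets one of the three marked points. Such a map factors through $\bar M_{1,d}$, which has smaller dimension. As $\mu_{2,0}$ is the diagonal, it follows that $p$ is a counit for $\mu_2$, and that $\delta=\mu_2[X]$ is a $\del_q$-cycle.

Thus $\Hom^{**}_\sT(\bX,\un)$ is an associative algebra over $\Hom^{**}_\sT(\un,\un)=K^{MW}_*(k)[q]$, with product $(\phi\otimes\psi)\mu_2$ and unit $p$. By Proposition~\ref{prop:duality} and Lemma~\ref{lem:hom}, the map $\phi\mapsto(\phi\otimes1)\delta$ identifies it with $QH^*(X,\sK^{MW}_*)$. This map sends $p$ to $[X]$. We define $*$ by transport of structure. Explicitly,
\begin{equation}\label{eqn:abstract}
a*b=(\phi_a\otimes\phi_b\otimes1)\sum_dq^d\,\Gamma_d .
\end{equation}

If $\mu_1=0$, then each $\Gamma_d$ is a cycle, and the $\phi_a$ act by slant products. So \eqref{eqn:abstract} becomes \eqref{eqn:product}, which proves (3).

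The same computation shows that the coalgebra $X$, with the diagonal as coproduct, gives the ordinary product on $H^*(X,\sK_*^{MW})[q]$. The coalgebras $X$ and $\bX$, with their cycles $\delta$, agree after extension of scalars to $\un/q$. This proves (1).

For (2), apply the symmetric monoidal functor $\sT\to\sT^M$. By Example~\ref{ex:low} and Lemma~\ref{lem:generic}, $\mu_1$ maps to zero in $\sA^M$. So the product there is given by \eqref{eqn:product}, with $\Gamma_d$ replaced by the cycle $\ev_*[\bar M_{2,d}]$. The stack $\bar M_{2,d}$ has the expected dimension and is generically a smooth scheme, so its fundamental class is its virtual class. The resulting formula is the definition of the small quantum product.
\end{proof}

\begin{remark}\label{rem:enum}
When $\mu_1=0$, classes $a,b,c\in\CW^*(X)$ of total codimension $n+Nd$ have a quadratic Gromov-Witten invariant
\[
\langle a,b,c\rangle_d=\deg({\rm pr}_1^*a\cdot{\rm pr}_2^*b\cdot{\rm pr}_0^*c\cdot\Gamma_d)\in\GW(k),
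\]
whose rank is the classical invariant. Suppose that $a,b,c$ are the classes of smooth subvarieties with oriented normal bundles. Suppose also that the stable maps meeting them at the marked points lie in the smooth locus of $M_{2,d}$ and are cut out transversally. By Kleiman's theorem this holds for general translates in a homogeneous variety. Since $\Gamma_d$ is the push-forward of an orientation, $\langle a,b,c\rangle_d$ is then the sum, over these maps $f$, of the traces from $k(f)$ to $k$ of forms of rank one.
\end{remark}

\section{Real points and holomorphic discs}\label{sec:real}

In this section $k=\R$ and $\rho=[-1]$. For a field $F\supset\R$, send $\eta$ to $-2$, and send $[u]$ to the characteristic function of the set of orderings of $F$ with $u<0$. This identifies $K^{MW}_*(F)[\rho^{-1}]$ with the ring of Laurent polynomials in $\rho$ over the locally constant integer-valued functions on the space of orderings. The identification is compatible with residues and transfers \cite{Jacobson}, \cite{Bachmann}.

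Let $y$ be a point of dimension $p$ of an $\R$-scheme $Y$. Such a function on the orderings of $\R(y)$ is the same as a semialgebraically constructible function on the real points of the closure of $y$, modulo functions with support of dimension less than $p$. A generator of $\omega_{\R(y)/\R}$ supplies an orientation. Hence
\[
C(Y)[\rho^{-1}]=S_*(Y(\R))[\rho^{\pm1}],
\]
where $S_*$ is the complex of integral semialgebraic chains with closed supports. For instance, $[\pi]\otimes d\pi\wedge\omega$ goes to the region $\pi<0$, whose boundary is the hypersurface $\pi=0$ oriented by $\omega$.

For $x\in X(\R)$, let $D_{m,d}(x)$ be the moduli space of holomorphic discs in $X(\C)$ with boundary in $X(\R)$, of Maslov index $Nd$, with cyclically ordered boundary points $p_0,\ldots,p_m$, such that $p_0$ maps to $x$.

\begin{theorem}\label{thm:real}
Let $x\in X(\R)$ be a point through which all rational curves of degree $d$ are free. This holds outside a proper closed subset of $X$, and everywhere if $X$ is homogeneous. Then the image of $(\mu_{m,d})_x$ in $S_*(X(\R)^m)$ is the push-forward under $(\ev_1,\ldots,\ev_m)$ of the fundamental chain of $D_{m,d}(x)$, with the orientation induced by $o$.
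\end{theorem}

\begin{proof}
The map $M_{m,d}\to X$ is smooth along the fiber over $x$. By transverse base change, $(\mu_{m,d})_x$ is given by the formulas of Construction~\ref{con:mu} on this fiber.

The chain $\tilde\alpha_{m,d}$ goes to the set of real points of $\tilde M_{m,d}$ over $x$ at which all the $u_j$ are negative, with multiplicity one. These points are real maps $f\colon\P^1\to X$ with $f(\infty)=x$, together with real points $z_1<\cdots<z_m$, modulo translation. By Schwarz reflection, restriction to the upper half plane identifies real maps of anticanonical degree $Nd$ with holomorphic discs of Maslov index $Nd$. The automorphisms of the upper half plane fixing $\infty$ are generated by translations and positive dilations.

Our set is therefore a union of open rays in the real line bundle $\T(\R)$, and the set of these rays is $D_{m,d}(x)$, up to a subset of smaller dimension. The residue $\del_0$ replaces each ray by its end point on the zero section. Pushing forward to $X(\R)^m$ gives the result.
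\end{proof}

\section{Some computations}\label{sec:ex}

\begin{ex}[Projective spaces]
Let $X=\P^n$, with $n\ge3$ odd and $N=n+1$. For $d\ge2$ we have $Nd-1>n$, so $\mu_{1,d}=0$. By \eqref{eqn:L}, $\sL$ has even degree. The scheme $M_{1,1}$ is the complement of the diagonal in $X\times X$, and two orientations of a line bundle on it differ by a constant. So Example~\ref{ex:low} gives
\[
\mu_1=\eta\qf{u}\,q\cdot[X]\circ p
\]
for some $u\in k^\times$, where $p$ is the structure map. Applying $\del_q$ to a rational point shows that $\eta q=0$ in $QH^*(X,\sK^{MW}_*)$.

The $W(k)$-module $H^*(\P^n,\sW)$ is free on $[X]$ and the class of a point; see for instance \cite[\S10]{Lev}. The spectral sequence for the $q$-adic filtration now gives $QH^*(\P^n,\sW)=W(k)$, concentrated in degree zero.
\end{ex}

\begin{ex}[Hypersurfaces]
Let $X\subset\P^{n+1}$ be a level hypersurface of degree $e$ and even index $N=n+2-e$, with hyperplane class $h$. Then
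\[
c_2(T_X)+(Nh/2)^2\equiv\binom e2h^2\bmod2,
\]
so we may take $c_1(\sL)\equiv\binom e2h\bmod 2$. If $e\equiv2,3\bmod4$, then $\mu_{1,1}=0$ by Example~\ref{ex:low}. If also $2N>n+1$, the other $\mu_{1,d}$ vanish for reasons of dimension. So \eqref{eqn:product} is an associative product on $\CW^*(X)[q]$. This applies to every smooth quadric of even dimension, and to a general cubic of odd dimension at least five.
\end{ex}

Finally, let $X=\Gr(2r,2s)$, with $0<r<s$. Put $r'=s-r$ and $N=2s$, and let $S$ and $Q$ be the tautological sub and quotient bundles. By Wendt's computation \cite{Wendt}, $H^*(X,\sW)$ is a free $W(k)$-module, and
\[
H^*(X,\sW)=W(k)[p_1,\ldots,p_r,\bar p_1,\ldots,\bar p_{r'}]/(p\cdot\bar p=1).
\]
Here $p=1+\sum p_i$ and $\bar p=1+\sum\bar p_i$ are the total Pontryagin classes of $S$ and $Q$, with $p_i$ and $\bar p_i$ in degree $4i$. Up to sign, $p_r=e(S)^2$ and $\bar p_{r'}=e(Q)^2$.

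\begin{theorem}\label{thm:Gr}
For $X=\Gr(2r,2s)$ we have $\mu_1=0$, and there is a $u\in k^\times$ such that
\[
QH^*(X,\sW)=W(k)[p_1,\ldots,p_r,\bar p_1,\ldots,\bar p_{r'},q]/(p\cdot\bar p=1+\qf{u}q^2).
\]
\end{theorem}

Comparing this with the presentation of the quantum cohomology of $\Gr(r,s)$ due to Witten and Siebert-Tian \cite{ST} gives the form stated in the introduction.

\begin{proof}
Let $h=c_1(S^\vee)$. From $[T_X]=2s[S^\vee]-[S\otimes S^\vee]$ we get $c_1(T_X)=2sh$ and $c_2(T_X)\equiv(s+1)h^2\bmod2$. So $X$ is spin, and by \eqref{eqn:L}, $\sL$ has odd degree on lines. Hence $\mu_{1,1}=0$.

If $f$ has degree $d$, then $f^*S$ has a trivial summand of rank at least $2r-d$. So two points $V,V'$ of the image satisfy $\dim V/(V\cap V')\le d$. For fixed $V$, such $V'$ form a variety of dimension $e(N-e)$, where $e=\min(d,2r,2r')$. For $d\ge2$ this is less than $Nd-1$. Thus $\mu_1=0$, and we may use \eqref{eqn:product}. Write $a*b=\sum_dq^d\,a*_db$.

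We claim that $*_1$ vanishes on $H^*(X,\sW)$. Extend scalars to $k(t)$, and let $g$ be the automorphism of $X$ given by ${\rm diag}(t,1,\ldots,1)$. Both $X$ and $M_{2,1}=\Mor_1$ are quotients of $\SL_{2s}$ by connected subgroups, so they are geometrically simply connected. Hence $g$ multiplies an orientation of either one by a constant. This constant is the determinant of $g$ on the tangent space at any rational fixed point.

The subvariety $\Gr(2r,2s-1)$ is fixed by $g$, and $g$ acts by $t$ on its normal bundle $S^\vee$. At a point of this subvariety the determinant is $t^{2r}$. At a parametrized line $f$ in it, the determinant is $t^{h^0(f^*S^\vee)}=t^{2r+1}$. So $g$ preserves the orientation of $X$ and multiplies $\Gamma_1$ by $\qf{t}$. Since $g$ fixes the Pontryagin classes, it follows that $(\qf{t}-1)(a*_1b)=0$ over $k(t)$. Taking the residue at $t=0$ of the coordinates in a $W(k)$-basis gives $a*_1b=0$, as claimed.

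Products of total degree less than $4s$ are therefore classical. Suppose that $r\le r'$; otherwise exchange the roles of $S$ and $Q$. For $i\ne j$, the product $p_i*p_j$ has degree less than $4s$, so the $p_i$ commute. They generate the ring modulo $q$, so together with $q$ they generate the whole ring. Hence $QH^*(X,\sW)$ is commutative. The relation $p*\bar p=1$ holds in degrees less than $4s$, and in degree $4s$ we have
\[
p_r*\bar p_{r'}=\langle p_r,\bar p_{r'},{\rm pt}\rangle_2\,q^2 .
\]

The classes $p_r$ and $\bar p_{r'}$ are represented by the smooth subvarieties $\{V\subset H\}$ and $\{V\supset B\}$, with orientations of their normal bundles. Here $H\subset k^{2s}$ has codimension two and $B$ has dimension two. Choose $H$, $B$ and a rational point $V_0$ in general position. By Remark~\ref{rem:enum}, the invariant is a weighted count of the conics through $V_0$ that meet both subvarieties.

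The subspaces parametrized by such a conic contain a common subspace of dimension $2r-2$ and lie in a common subspace of dimension $2r+2$. These must be $V_0\cap H$ and $V_0+B$. The conic thus lies in a fixed $\Gr(2,4)$, where the three conditions become three general points. There is exactly one conic through three general points of a quadric. So the invariant is a form $\qf{u}$ of rank one.

We obtain a homomorphism of graded rings from the ring in the statement to $QH^*(X,\sW)$. It is an isomorphism modulo $q$, and $q$ is not a zero divisor in the target. By induction on the degree, it is an isomorphism.
\end{proof}

\end{document}
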